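\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Schr\"odinger cocycles at large coupling]{Large coupling asymptotics of the Lyapunov exponent for Schr\"odinger cocycles over expanding circle maps and toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Schr\"odinger cocycle with bounded potential $\la v$ over $x\mapsto bx \pmod 1$, where $b\ge2$ is any fixed integer, we prove that $\inf_E L(E)\sim\log\la$ as $\la\to\infty$ if and only if all level sets of $v$ have measure zero. For a class containing every non-constant real-analytic $v$ we obtain $L(E)=\int\log|\la v-E|\,dx+O(\la^{-\beta}\log\la)$, uniformly in $E$ and $b$. In contrast, a smooth $v$ with one arbitrarily small flat set can have $L(0)=0$ for all $\la$. For analytic $v$ the asymptotic formula is also proved over every ergodic toral automorphism.
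\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $b\ge 2$ and let $T(x)=bx \pmod 1$ act on $\T=\R/\Z$, equipped with Lebesgue measure $\mu$. A bounded measurable function $v:\T\to\R$, a coupling constant $\la>0$ and an energy $E\in\R$ determine the Schr\"odinger cocycle $(x,y)\mapsto(Tx,A_E(x)y)$, where
$$
A_E(x)=\begin{pmatrix}0&1\\-1&\la v(x)-E\end{pmatrix}.
$$
Its Lyapunov exponent is
$$
L(E)=\lim_{n\to\infty}\frac1n\int\log\|A^n_E(x)\|\,d\mu(x),\qquad A_E^n(x)=A_E(T^{n-1}x)\cdots A_E(x).
$$
The same definitions make sense over any probability preserving system $(X,\mu,T)$.

We look for lower bounds on $L(E)$ that hold at all energies when $\la$ is large. The problem of finding classes of $v$ for which $\inf_EL(E)\ge c\log\la$ was posed, for the doubling map, by Damanik \cite{D}.

We recall what is known. For non-constant $v$ the exponent is positive for a.e.\ $E$ \cite{DK}, and off a discrete set if $v$ is also H\"older continuous \cite{ADZ}. Small coupling is treated in \cite{CS,BB}. At large coupling, bounds of order $\log\la$ hold outside small sets of energies \cite{Kr,ShS}. Such bounds at \emph{all} energies have been obtained in three situations. Herman's method \cite{H} covers trigonometric polynomials. Zhang \cite{Z} proved $L(E)\ge\log\la-C$ when $v$ is monotone on $(0,1)$ with derivative bounded away from zero, and Chiem \cite{C1,C2} extended this to monotone anti-H\"older functions and to toral maps. Finally, Bjerkl\"ov \cite{Bj} proved $L(E)>(\log\la)/4$ for a class $\mathcal V^1$ of $C^1$ functions containing the non-constant analytic ones, under the condition $b\ge\la^3$; see \cite{ZL} for higher dimensions. He asked whether $b$ can be taken independent of $\la$, and noted that the analytic case was open for fixed $b$.

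In this paper we remove the condition on $b$ and determine exactly when the optimal bounds hold. Rates are expressed in terms of the following property.

\begin{defi}
Let $0<\beta\le1$. We call $v$ \emph{$\beta$-regular} if there is a constant $K$ such that $\mu\{|v-a|<\ve\}\le K\ve^\beta$ for all $a\in\R$ and $\ve>0$.
\end{defi}

The functions in $\mathcal V^1$, and the monotone functions just mentioned, are $\beta$-regular for some $\beta$. So is every non-constant real-analytic function on $\T^d$ \cite[Lemma 11.4]{GS}.

\begin{thm}\label{T1}
Let $b\geq2$ and let $v:\T\to\R$ be bounded and measurable.
\begin{enumerate}
\item[(a)] We have $\lim_{\la\to\infty}\inf_{E}L(E)/\log\la=1$ if and only if every level set of $v$ has measure zero.
\item[(b)] Let $v$ be Riemann integrable. There is a constant $C$ such that $L(E)\ge\log\la-C$ for all $E$ and all large $\la$ if and only if $\inf_{a\in\R}\int\log|v-a|\,d\mu>-\infty$.
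\item[(c)] Let $v$ be Riemann integrable and $\beta$-regular. Then, for all $E$ and all large $\la$,
$$
\Big|L(E)-\int\log|\la v-E|\,d\mu\Big|\le C\la^{-\beta}\log\la .
$$
\end{enumerate}
In (b) and (c), both $C$ and the threshold for $\la$ can be chosen to depend on $v$ only.
\end{thm}

Regular functions satisfy the condition in (b). Thus $L(E)\ge\log\la-C(v)$ for every $v\in\mathcal V^1$, every $b\ge2$ and every $E$, which answers both questions from \cite{Bj}. One might hope that some bound $c\log\la$ holds for all smooth non-constant $v$. This is false.

\begin{thm}\label{T2}
For every $b\ge2$ and $\ve>0$ there is a $v\in C^\infty(\T,\R)$ such that $\mu\{v=0\}<\ve$, all other level sets of $v$ are finite, and $L(0)=0$ for every $\la>0$.
\end{thm}

Part (a) of Theorem \ref{T1} is a case of a general statement. As in Kotani theory \cite{Ko}, call $v$ \emph{non-deterministic} if it does not agree a.e.\ with a measurable function of $(v\circ T,v\circ T^2,\dots)$.

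\begin{thm}\label{T3}
Let $(X,\mu,T)$ be ergodic and let $v$ be bounded, measurable and non-deterministic. Then $\lim_{\la\to\infty}\inf_{E}L(E)/\log\la=1$ if and only if every level set of $v$ has measure zero.
\end{thm}

Over invertible maps, such as Arnold's cat map, smooth functions may well be deterministic. A second argument handles analytic functions there.

\begin{thm}\label{T4}
Let $T\in GL(d,\Z)$ have no root of unity as an eigenvalue, and let it act on $\T^d$ with Lebesgue measure. Let $v:\T^d\to\R$ be real-analytic and non-constant, hence $\beta$-regular for some $\beta$. There is a constant $C=C(v,T)$ such that, for all $E$ and all large $\la$,
$$
\Big|L(E)-\int\log|\la v-E|\,d\mu\Big|\le \la^{-\beta}(\log\la)^C .
$$
In particular, $\inf_EL(E)\ge\log\la-O(1)$.
\end{thm}

\begin{rem}
(a) The power of $\la$ in Theorem \ref{T1}(c) cannot be improved (Remark \ref{R_sharp}). Large coupling is needed even for analytic $v$, by the example recalled in \cite[Section 1]{Bj}. We do not decide which functions with a level set of positive measure satisfy a bound $c\log\la$ with some $0<c<1$.

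(b) As in \cite{Bj}, which builds on \cite{V}, we estimate the time that a projective orbit spends in a bad region. The difference is that we multiply the matrices in reverse order. The orbit then branches at each step, and no control of derivatives is required. That expanding maps produce non-deterministic potentials is the observation of \cite{DK}. Complexification of the phase, used for Theorem \ref{T4}, goes back to \cite{H,SS}. Large coupling asymptotics for independent and for quasi-periodic potentials are found in \cite{ACS,HM}.

(c) Cancellation in products of Schr\"odinger matrices is also the central issue for the standard map, where positive entropy at large parameters was recently announced \cite{O,Sl}. There the base map depends on the coupling. We use nothing from these works.
\end{rem}

\section{Preliminaries}

In this section $(X,\mu,T)$ is any probability preserving system and $v$ is bounded and measurable. Throughout the paper $\la$ is large. Neither the constants $c,C$ nor the conditions on $\la$ depend on $E$ or on the time $n$. We write
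$$
W=\la v-E,\qquad A=A_E,\qquad p=\mu\{|W|<2\}.
$$

\subsection{Projective action}
Put
$$
M_n(x)=A(x)A(Tx)\cdots A(T^{n-1}x),\qquad Y_n(x)=M_n(x)\binom01 .
$$
With $D=\operatorname{diag}(1,-1)$ we have $A^{t}=DAD$, so $M_n=D(A_E^n)^tD$. Hence $L(E)$ can be computed from $M_n$. Note that $Y_{n+1}(x)=A(x)Y_n(Tx)$. Let $r_n(x)\in\R\cup\{\infty\}$ be the slope of $Y_n(x)$. From
\begin{equation}\label{step}
A(x)\binom1r=r\binom{1}{W(x)-1/r}
\end{equation}
we obtain
\begin{equation}\label{rec}
r_0=\infty,\qquad r_{n+1}(x)=W(x)-\frac1{r_n(Tx)} .
\end{equation}
The \emph{bad sets} are $B_n=\{x:|r_n(x)|<1\}$.

\subsection{Elementary probability}
For a bounded sequence let $\av{a_n}=\limsup_{N}\frac1N\sum_{n<N}a_n$. This quantity is subadditive and is unchanged by a shift of the index. Our task will be to bound
$$
\kappa=\av{\mu(B_n)}.
$$
Orbits rarely enter the bad region, and so on average they rarely leave it:

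\begin{lemma}\label{L_bal}
For all $j\ge1$ we have $\mu(B_{n+j}\setminus T^{-j}B_n)\le jp$ and $\av{\mu(T^{-j}B_n\setminus B_{n+j})}\le jp$. If $p=0$, then $\kappa=0$.
\end{lemma}

\begin{proof}
By (\ref{rec}), $B_{n+1}\setminus T^{-1}B_n\subset\{|W|<2\}$. Iterating gives the first bound. Since $B_0=\emptyset$, it also gives the last assertion. The second bound follows by summing the identity
$$
\mu(T^{-j}B_n\setminus B_{n+j})=\mu(B_n)-\mu(B_{n+j})+\mu(B_{n+j}\setminus T^{-j}B_n)
$$
over $n$.
\end{proof}

\subsection{Bounds}

\begin{lemma}\label{L_bounds}
For all $E$,
$$
\int\log^+(|W|-1)\,d\mu-4\kappa\log\la\le L(E)\le\int\log(1+|W|)\,d\mu ,
$$
where $\log^+s=\log\max(1,s)$.
\end{lemma}

\begin{proof}
Use the maximum norm on $\R^2$. Then $\|A^{\pm1}\|\le1+|W|$, which gives the upper bound. Let
$$
d_n(x)=\log\|Y_{n+1}(x)\|-\log\|Y_n(Tx)\|.
$$
If $Tx\notin B_n$, then $Y_n(Tx)$ is proportional to a unit vector $(s,1)^t$ with $|s|\le1$. This vector is mapped to $(1,W(x)-s)^t$, so $d_n(x)\ge\log^+(|W(x)|-1)$. At all other points $d_n(x)\ge-\log(1+|W(x)|)$. Therefore
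$$
\int d_n\,d\mu\ge\int\log^+(|W|-1)\,d\mu-2\mu(B_n)\log(1+\|W\|_\infty).
$$
Since $\sum_{n<N}\int d_n\,d\mu=\int\log\|Y_N\|\,d\mu$, we get
$$
L(E)\ge\int\log^+(|W|-1)\,d\mu-2\kappa\log(1+\|W\|_\infty).
$$
If $p=0$, then $\kappa=0$. If $p>0$, then $|E|\le\la\|v\|_\infty+2$, and so $1+\|W\|_\infty\le\la^2$.
\end{proof}

\begin{lemma}\label{L_reg}
If $v$ is $\beta$-regular, then $\big|L(E)-\int\log|W|\,d\mu\big|\le C(\kappa+\la^{-\beta})\log\la$.
\end{lemma}

\begin{proof}
Both integrands in Lemma \ref{L_bounds} differ from $\log|W|$ by at most $2\log(1+1/|W|)$. Moreover,
$$
\int\log\Big(1+\frac1{|W|}\Big)d\mu=\int_0^\infty\frac{\mu\{|W|<t\}}{t(1+t)}\,dt\le\int_0^\la\frac{K(t/\la)^\beta}{t(1+t)}\,dt+\frac1\la\le C\la^{-\beta}\log\la.\qedhere
$$
\end{proof}

\section{Geometry}

In view of Lemma \ref{L_bal}, $\kappa$ is small as soon as a definite proportion of the bad orbits is forced to escape. We give two mechanisms which force this.

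\subsection{Inverse branches}
If $Tx=Tx'$, then (\ref{rec}) shows that $r_{n+1}(x)$ and $r_{n+1}(x')$ differ by $\la(v(x)-v(x'))$. When this difference is large, at most one of the two points is bad. The next lemma states this for a general system.

\begin{lemma}\label{L_esc}
Let $\F$ be a $\sigma$-algebra for which all $v\circ T^j$, $j\ge1$, are measurable. Let $a\in\R$, $\gamma>0$ and
$$
h=\min\{\mu(v\le a\mid\F),\ \mu(v\ge a+\gamma\mid\F)\}.
$$
If $\la\ge2/\gamma$, then $\av{\int_{T^{-1}B_n}h\,d\mu}\le p$.
\end{lemma}

\begin{proof}
The function $r_n\circ T$ is $\F$-measurable. By (\ref{rec}), $x\in B_{n+1}$ means that $v(x)$ lies in the open interval with radius $1/\la$ and centre $(E+1/r_n(Tx))/\la$; the interval is empty if $r_n(Tx)=0$. This interval misses one of the half-lines $(-\infty,a]$ and $[a+\gamma,\infty)$, and which one it misses is determined by $\F$. Thus $\mu(X\setminus B_{n+1}\mid\F)\ge h$. Integrating over $T^{-1}B_n\in\F$ gives
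$$
\int_{T^{-1}B_n}h\,d\mu\le\mu(T^{-1}B_n\setminus B_{n+1}),
$$
and Lemma \ref{L_bal} applies.
\end{proof}

\begin{lemma}\label{L_circle}
Let $T(x)=bx \pmod 1$, and let $v$ be Riemann integrable and not a.e.\ constant. Then $\kappa\le Cp$, where $C$ and the threshold for $\la$ depend only on $v$.
\end{lemma}

\begin{proof}
Let $\F$ consist of the preimages under $T$ of measurable sets. Conditioning on $\F$ means averaging over the $b$ inverse branches. So Lemma \ref{L_esc} gives $\av{\int_{B_n}g\,d\mu}\le p$, where
$$
g(y)=\frac1b\min\Big(\#\{x\in T^{-1}y:v(x)\le a\},\ \#\{x\in T^{-1}y:v(x)\ge a+\gamma\}\Big).
$$
The function $v$ is continuous a.e., so it takes different values at two points of continuity. Hence we can choose $a$, $\gamma$ and two intervals of some length $\eta>0$ such that $v\le a$ on one of them and $v\ge a+\gamma$ on the other. If $b\ge2/\eta$, then $g\ge\eta/2$ everywhere, and so $\kappa\le2p/\eta$.

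Only finitely many $b$ remain, so from now on all choices may depend on $b$. As $v$ is not a.e.\ constant, there is a largest $j\ge0$ for which $v$ is a.e.\ $b^{-j}$-periodic. Then $v=\tilde v\circ T^j$ a.e., where $\tilde v(y)=v(b^{-j}y)$ for $0\le y<1$. Replacing $v$ by the Riemann integrable function $\tilde v$ changes neither $p$ nor $\mu(B_n)$. We may therefore assume that $v$ is not a.e.\ $1/b$-periodic.

Some point then has two preimages at which $v$ is continuous and takes different values. Hence, for a new choice of $a$ and $\gamma$, we have $g\ge1/b$ on an interval $I=[ib^{-m},(i+1)b^{-m})$. It follows that $\av{\mu(I\cap B_n)}\le bp$. Since $T^m$ maps $I$ affinely onto $\T$,
$$
b^{-m}\mu(B_n)=\mu(I\cap T^{-m}B_n)\le\mu(I\cap B_{n+m})+\mu(T^{-m}B_n\setminus B_{n+m}).
$$
By Lemma \ref{L_bal}, $\kappa\le b^m(b+m)p$.
\end{proof}

\subsection{Stable lines}\label{S_stable}
This subsection is used only for Theorem \ref{T4}, and $T$ and $v$ are as in that theorem. Let $V\subset\R^d$ be the stable subspace of $T$. Choose a norm on $V$ with $|Ty|\le\theta|y|$ for some $\theta<1$. Scale it so that $v$ extends holomorphically to a neighbourhood of
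$$
\Omega=\{x+iy:\ x\in\T^d,\ y\in V,\ |y|\le1\}.
$$
Since $T\Omega\subset\Omega$, the vectors $Y_n$ extend holomorphically to $\Omega$, and they have no zeros. Their slopes $r_n$ take values in the Riemann sphere and satisfy (\ref{rec}).

We first show that $W$ has nearly real zeros along every long stable segment in a suitable direction.

\begin{lemma}\label{L_zero}
There are $e\in V$ with $|e|\le1$ and $N\geq 1$ such that the following holds for all small $\delta>0$. If $\operatorname{dist}(a,v(\T^d))\le\delta^N$, then for every $x\in\T^d$ there is a $t_0\in\mathbb C$ with
$$
v(x+t_0e)=a,\qquad|\re t_0|\le\delta^{-N},\qquad|\im t_0|\le\delta .
$$
\end{lemma}

\begin{proof}
The group $\Gamma=\{q\in\Z^d:q\perp V\}$ is mapped onto itself by $T^t$. The eigenvalues of $T^t|_\Gamma$ have modulus at least $1$ and product $\pm1$, so by Kronecker's theorem they are roots of unity. Hence $\Gamma=\{0\}$.

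The space $V$ has a basis $e_1,\dots,e_j$ with coordinates in a real number field. Take a real algebraic $\xi$ of degree at least $j$ over this field, and let $e$ be a small rational multiple of $\sum_i\xi^{i-1}e_i$. Then $q\cdot e\ne0$ for all $q\in\Z^d\setminus\{0\}$. Since $e$ has algebraic coordinates, taking field norms gives $|q\cdot e|\ge c|q|^{-\tau}$ for some $\tau$.

Given a ball of radius $\ve$ in $\T^d$, take a smooth function $\chi$ supported in it with $\int\chi\,d\mu=1$ and $\sum_q|q|^\tau|\hat\chi(q)|\le C\ve^{-N_1}$. The mean of $\chi(x+te)$ over $t\in[-\ell,\ell]$ is $1+O(\ve^{-N_1}/\ell)$. Thus every segment $x+[-\ell,\ell]e$ with $\ell\ge C\ve^{-N_1}$ is $\ve$-dense.

In particular $v$ is not constant on any line parallel to $e$. By analyticity and compactness there is an $m$ such that $\max_{1\le i\le m}|\partial_e^iv|\ge c$ on $\T^d$. Suppose that $F(t)=v(x'+te)-a$ has no zero in $|t|<\delta$. Harnack's inequality for $\log(C/|F|)$ gives $|F|\le C|F(0)|^{1/3}$ on $|t|\le\delta/2$. Cauchy's estimates then give $c\le C\delta^{-m}|F(0)|^{1/3}$, that is, $|F(0)|\ge c\delta^{3m}$.

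Now take $\ve=\delta^{3m+1}$ and $N$ large. The segment $x+[-\tfrac12\delta^{-N},\tfrac12\delta^{-N}]e$ is $\ve$-dense, so it contains a point $x'$ with $|v(x')-a|\le C\delta^{3m+1}$. The corresponding $F$ has a zero in $|t|<\delta$.
\end{proof}

The next two lemmas show that $r_n$ is nearly constant on most small stable discs. For meromorphic $f$ let
$$
S(f,s)=\int_{|t|<s}\frac{|f'|^2}{(1+|f|^2)^2}\,dA
$$
be the spherical area, with multiplicity, of the image of the disc $|t|<s$. We put $S(f,s)=0$ if $f\equiv\infty$.

\begin{lemma}\label{L_area}
Assume that $p>0$. Let $n\geq0$, $w\in V$ and $0<2s|w|\le1$, and put $f_x(t)=r_n(x+tw)$. Then $\int S(f_x,s)\,d\mu(x)\le Cs|w|\log\la$.
\end{lemma}

\begin{proof}
Use the Euclidean norm on $\mathbb C^2$, and for $y\in V$ with $|y|\le1$ put
$$
\Psi_n(y)=\int\big(\log\|Y_n(x+iy)\|-\log\|Y_n(x)\|\big)\,d\mu(x),\qquad m_n=\max_{|y|\le1}\Psi_n(y).
$$
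The function $t\mapsto\int\log\|Y_n(x+ty)\|\,d\mu(x)$ is smooth, subharmonic, independent of $\re t$ and invariant under complex conjugation. So on each line through the origin $\Psi_n$ is convex and even, and it vanishes at $0$. Thus $0\le\Psi_n(y)\le|y|m_n$.

Since $p>0$, we have $\|A^{\pm1}\|\le C\la$ on $\Omega$. Hence $\Psi_{n+1}(y)\le\Psi_n(Ty)+C\log\la$, and so $m_{n+1}\le\theta m_n+C\log\la$. As $m_0=0$, this gives $m_n\le C\log\la$ for all $n$.

Finally, $\Delta_t\log\|Y_n(x+tw)\|=2|f_x'|^2/(1+|f_x|^2)^2$. With $\varphi(\sigma)=\Psi_n(\sigma w)$ we get
$$
\int S(f_x,s)\,d\mu=\frac12\int_{|t|<s}\varphi''(\im t)\,dA\le2s\varphi'(s)\le2\varphi(2s)\le4s|w|m_n.\qedhere
$$
\end{proof}

\begin{lemma}\label{L_flat}
There is an absolute constant $\alpha>0$ such that if $f$ is meromorphic in $|t|<2\ell$, $S(f,2\ell)\le\alpha$ and $|f(0)|\le1/2$, then $|f|<1$ on $|t|\le\ell$.
\end{lemma}

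\begin{proof}
This is the classical length--area argument. Let $l(\rho)$ be the spherical length of the image of the circle $|t|=\rho$. By Cauchy--Schwarz, $\int_\ell^{2\ell}l(\rho)^2(2\pi\rho)^{-1}d\rho\le\alpha$. So for some $\rho\in(\ell,2\ell)$ this image lies in a closed spherical cap of radius $C\sqrt\alpha$. By the open mapping theorem, the image of $|t|<\rho$ either lies in the cap or covers its complement. For small $\alpha$ the area bound excludes the second case, and a cap of this size containing $f(0)$ lies in the unit disc.
\end{proof}

We also need a version of the two-constants theorem.

\begin{lemma}\label{L_two}
Let $u$ be continuous and subharmonic on the closed unit disc, with $0\le u\le M$, and let $0<\delta\le1/4$. If the set $J=\{t\in[-1,1]:u(t)>0\}$ has measure at most $\delta^3$, then $u(t_0)\le CM\delta$ whenever $|t_0|\le\delta$.
\end{lemma}

\begin{proof}
In each of the upper and lower half-discs the maximum principle gives $u\le M(\omega_1+\omega_2)$. Here $\omega_1$ is the harmonic measure of the semicircle, and $\omega_2$ is the Poisson integral of $1_J$ in the half-plane. For $|t|\le1/2$ we have
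$$
\omega_1(t)\le C|\im t|,\qquad\omega_2(t)\le\min(1,\delta^3/|\im t|)\le\delta^{3/2}|\im t|^{-1/2}.
$$
Both bounds have mean at most $C\delta$ over the disc $|t-t_0|\le\delta$. The sub-mean value inequality completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}]
If $\mu\{v=a\}=q>0$, then Lemma \ref{L_bounds} gives $L(\la a)\le(1-q)\log(1+2\la\|v\|_\infty)$, so the limit cannot be $1$.

Assume now that all level sets are null. The distribution function of $v$ is then uniformly continuous, so
$$
\omega(\ve):=\sup_a\mu\{|v-a|<\ve\}\to0\quad\text{as }\ve\to0 .
$$
Let $\F$ be generated by the functions $v\circ T^j$, $j\ge1$. As $v$ is non-deterministic, its conditional law given $\F$ fails to be a point mass on a set of positive measure. Hence there are rational $a$ and $\gamma>0$ for which the function $h$ of Lemma \ref{L_esc} has positive integral. Write $h=g\circ T$ with $0\le g\le1$. Then $\av{\int_{B_n}g\,d\mu}\le p$. By Lemma \ref{L_bal},
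$$
\int_{B_{n+j}}g\circ T^j\,d\mu\le\int_{T^{-j}B_n}g\circ T^j\,d\mu+jp=\int_{B_n}g\,d\mu+jp .
$$
So the averages $g_m=\frac1m\sum_{j<m}g\circ T^j$ satisfy $\av{\int_{B_n}g_m\,d\mu}\le mp$. With $\bar g=\int g\,d\mu>0$ we conclude that
$$
\kappa\bar g\le m\,\omega(2/\la)+\|g_m-\bar g\|_{L^1}\qquad\text{for all }m\geq1 .
$$
Let $\la\to\infty$ and then $m\to\infty$. By the ergodic theorem, $\sup_E\kappa\to0$ as $\la\to\infty$.

For fixed $\ve>0$ and large $\la$, Lemma \ref{L_bounds} gives
$$
L(E)\ge(1-\omega(\ve))\log(\la\ve-1)-4\kappa\log\la .
$$
As $\ve$ is arbitrary, $\liminf_{\la\to\infty}\inf_EL(E)/\log\la\ge1$. The matching upper bound follows from $L(0)\le\log(1+\la\|v\|_\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) Necessity was proved above without using non-determinism. For sufficiency, suppose that $v$ is a.e.\ a function of $(v\circ T^j)_{j\ge1}$. By induction it is a.e.\ a function of $(v\circ T^j)_{j\ge n}$, and hence $b^{-n}$-periodic, for every $n$. So it is a.e.\ constant. Thus a function with null level sets is non-deterministic, and Theorem \ref{T3} applies.

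(b) Put $U(a)=\int\log|v-a|\,d\mu$. By Lemma \ref{L_bounds},
$$
L(\la a)-\log\la\le\int\log(\la^{-1}+|v-a|)\,d\mu,
$$
and the right hand side decreases to $U(a)$ as $\la\to\infty$. This proves necessity.

Conversely, let $U$ be bounded below and put $a=E/\la$. If $p>0$, then $|a|\le\|v\|_\infty+1$, and so
$$
p\log(\la/2)\le\int\log^+\frac1{|v-a|}\,d\mu=\int\log^+|v-a|\,d\mu-U(a)\le C .
$$
Lemma \ref{L_circle} now gives $\kappa\log\la\le C$. Since $\log^+(|W|-1)\ge\log|W|-\log2$, Lemma \ref{L_bounds} yields $L(E)\ge\log\la+U(a)-C$.

(c) We have $p\le K(2/\la)^\beta$, so the claim follows from Lemmas \ref{L_circle} and \ref{L_reg}.
\end{proof}

\begin{rem}\label{R_sharp}
Take $v(x)=\cos2\pi x$, which is $\frac12$-regular, and $E=\la+2$. Then $W\le-2$, and by induction $-|W|\le r_n\le-1$ for $n\geq1$. In the notation of the proof of Lemma \ref{L_bounds},
$$
d_n=\log|r_{n+1}|\le\log|W|-\frac1{|W|\,|W\circ T|}\qquad(n\ge1).
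$$
The columns of $M_n$ are $-Y_{n-1}$ and $Y_n$, so $L(E)$ is at most the integral of the right hand side. For $|x|\le\la^{-1/2}$ both $|W|$ and $|W\circ T|$ are bounded in terms of $b$. Hence $L(E)\le\int\log|W|\,d\mu-c(b)\la^{-1/2}$.
\end{rem}

\section{Proof of Theorem \ref{T2}}

Choose an odd integer $N=2k+1\geq3$ with $1/N<\ve/2$. We first construct a Rokhlin tower of height $N$. Let $I=[0,b^{-m})$ with $N\mu(I)<\ve/2$, and let $\tau(x)=\min\{n\ge0:T^nx\in I\}$, which is finite a.e. Put
$$
F=\{x:\tau(x)\in\{N,2N,3N,\dots\}\}.
$$
If $x\in F$ and $1\le j<N$, then $\tau(T^jx)=\tau(x)-j$, so $T^jx\notin F$. The numbers $\mu\{\tau=n\}$ are non-increasing in $n$, so $N\mu(F)\ge\mu\{\tau\ge N\}>1-\ve/2$. As $F$ is a countable union of intervals, it contains a finite union $G$ of disjoint open intervals with $N\mu(G)>1-\ve/2$. The sets $G,T^{-1}G,\dots,T^{-2k}G$ are pairwise disjoint.

Take $f\in C^\infty(\T,\R)$ which is positive on $G$, vanishes elsewhere, and takes each positive value finitely many times. Define
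$$
v=\sum_{j=0}^{2k}\operatorname{sgn}(j-k)\,f\circ T^j .
$$
The non-zero level sets of $v$ are finite, and $\mu\{v\ne0\}=2k\mu(G)>1-\ve$.

Suppose that $T^nx\in G$ with $n\ge2k$, and put $w=\la f(T^nx)$. At the times $n-2k,\dots,n$ the potential $\la v$ takes the values
$$
\underbrace{w,\dots,w}_{k},\ 0,\ \underbrace{-w,\dots,-w}_{k}.
$$
Different visits to $G$ give disjoint blocks of times, and the potential vanishes outside the blocks. Let $P(w)=\left(\begin{smallmatrix}0&1\\-1&w\end{smallmatrix}\right)$, and let $R=P(0)$, which is a rotation. Direct multiplication gives $P(w')RP(w)=-P(w+w')$, and hence
$$
P(-w)^kRP(w)^k=(-1)^kR .
$$
Therefore, apart from an incomplete block at each end, $A_0^n(x)$ is a product of rotations. It is bounded uniformly in $n$ and $x$, and so $L(0)=0$. \qed

\section{Proof of Theorem \ref{T4}}

By Lemma \ref{L_reg} it suffices to prove that $\kappa\le\la^{-\beta}(\log\la)^C$. By Lemma \ref{L_bal} we may assume that $p>0$, so that $\operatorname{dist}(E/\la,v(\T^d))<2/\la$. With $e$ and $N$ from Lemma \ref{L_zero}, put
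$$
k=\lfloor(\log\la)^2\rfloor,\qquad\delta=(\log\la)^{-4},\qquad\ell=\delta^{-N}+1 .
$$
We discard two small sets. The first is
$$
Q=\{x:|W(T^jx)|<k^2\text{ for some }0\le j<k\},\qquad\mu(Q)\le Kk(k^2/\la)^\beta .
$$
The second is the set $Z_n$ of those $x$ for which $f(t)=r_n(T^kx+tT^ke)$ has $S(f,2\ell)>\alpha$. Lemma \ref{L_area} with $w=T^ke$ and Markov's inequality give
$$
\mu(Z_n)\le C\ell\theta^k\log\la\le1/\la .
$$

\begin{lemma}\label{L_key}
Let $x\in B_{n+k}\setminus(Q\cup Z_n)$. Then the set of $t\in[-\ell,\ell]$ for which
$$
x+te\in(T^{-k}B_n\setminus B_{n+k})\cup Q
$$
has measure at least $\delta^3$.
\end{lemma}

\begin{proof}
For $z\in\Omega$ with $r_n(T^kz)\ne\infty$ define
$$
H(z)=\Big(\prod_{j=0}^{k-1}W(T^jz)\Big)\cdot(1,\ 0)\,M_k(z)\binom1{r_n(T^kz)} .
$$
This function vanishes at the zeros of $W$. We claim that it is close to $1$ on $B_{n+k}\setminus Q$.

Indeed, let $x'\in B_{n+k}\setminus Q$ and put $s_j=r_{n+k-j}(T^jx')$ for $0\le j\le k$. By (\ref{rec}) we have $1/s_{j+1}=W(T^jx')-s_j$. Since $|s_0|<1$, induction gives
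\begin{equation}\label{small}
0<|s_j|\le\frac1{k^2-1}\qquad(1\le j\le k).
\end{equation}
Thus $W(T^jx')s_{j+1}=1+s_js_{j+1}=1+O(k^{-2})$ for $0\le j<k$. By (\ref{step}),
\begin{equation}\label{near1}
H(x')=\prod_{j=0}^{k-1}W(T^jx')s_{j+1}=1+O(1/k).
\end{equation}

Applied to $x'=x$, (\ref{small}) gives $|r_n(T^kx)|\le1/2$. As $x\notin Z_n$, Lemma \ref{L_flat} shows that $|r_n(T^kx+tT^ke)|<1$ for all complex $|t|\le\ell$. This has two consequences. First, $x+te\in T^{-k}B_n$ for all $t\in[-\ell,\ell]$. Second, $t\mapsto H(x+te)$ is holomorphic and bounded by $(C\la)^{2k}$ on the set $\{|t|\le\ell,\ |\im t|\le1\}$.

By Lemma \ref{L_zero} there is a $t_0$ with $W(x+t_0e)=0$, $|\re t_0|\le\ell-1$ and $|\im t_0|\le\delta$. On the disc $|t-\re t_0|\le1$ consider the subharmonic function
$$
u(t)=\log^+\big(2|H(x+te)-1|\big).
$$
It satisfies $0\le u\le Ck\log\la$ and $u(t_0)=\log2$. By (\ref{near1}) it vanishes at every real $t$ for which $x+te\in B_{n+k}\setminus Q$. If the remaining real $t$ in the disc formed a set of measure less than $\delta^3$, then Lemma \ref{L_two} would give
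$$
\log2\le C\delta k\log\la\le C/\log\la,
$$
which is false for large $\la$. For each of these remaining $t$, the point $x+te$ lies in $T^{-k}B_n$ but not in $B_{n+k}\setminus Q$. This proves the lemma.
\end{proof}

Integrate the conclusion of Lemma \ref{L_key} over $x$. By Fubini's theorem and the translation invariance of $\mu$,
$$
\delta^3\mu\big(B_{n+k}\setminus(Q\cup Z_n)\big)\le2\ell\big(\mu(T^{-k}B_n\setminus B_{n+k})+\mu(Q)\big).
$$
Averaging over $n$ and using Lemma \ref{L_bal}, we obtain
$$
\kappa\le\mu(Q)+\la^{-1}+2\ell\delta^{-3}\big(kp+\mu(Q)\big).
$$
Here $p\le K(2/\la)^\beta$, and $k$, $\ell$ and $\delta^{-1}$ are bounded by powers of $\log\la$. Hence $\kappa\le\la^{-\beta}(\log\la)^C$, which proves the asymptotic formula. The last assertion of the theorem follows since $\int\log|v-a|\,d\mu$ is bounded below in $a$ for $\beta$-regular $v$. \qed

\end{document}
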